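# On the Krylov–Safonov exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider driftless diffusions in $\mathbb R^n$, $n\ge3$, whose covariance matrices have eigenvalues between $1$ and $K$. Their harmonic functions are Hölder continuous, with an exponent that depends only on $n$ and $K$. We show that for large $K$ the best such exponent lies between $\exp(-CK^{n-1})$ and $\exp(-cK^{n-1})$. The upper bound comes from a diffusion with two interlaced regions that almost never communicate, built from Bessel-type barriers on many scales. As a consequence, the constant in Harnack's inequality is at least $\exp(cK^{n-1})$.

*AMS subject classifications.* Primary 60J60, 35B65; secondary 35J15.

*Key words.* Effective dimension, Bessel process, Krylov–Safonov estimate, Harnack inequality, laminate.

## 1. Introduction

The harmonic functions of Brownian motion are smooth, and a linear change of variables extends this to any constant nonsingular covariance. Much less can be said uniformly over the diffusions

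$$X(t)=x+\int_0^t\sigma(X(s))\,dW(s),\qquad I\le A:=\sigma\sigma^{\top}\le KI, \tag{1.1}$$

with generator $\mathcal A=\frac12\operatorname{tr}(AD^2)$. Krylov and Safonov [9] proved that solutions of $\mathcal Ah=0$ in the unit ball satisfy

$$\operatorname{osc}_{B_\rho}h\le C_*\rho^{\alpha}\sup_{B_1}|h|,\qquad 0<\rho<1, \tag{1.2}$$

with constants that do not depend on the smoothness of $A$.

Let $\alpha(n,K)$ be the supremum of those $\alpha\in(0,1]$ for which (1.2) holds, with *some* $C_*=C_*(n,K,\alpha)$, for all smooth $A$ and $h$. In the plane $\alpha(2,K)=1$; see Nirenberg [16]. For $n\ge3$, Safonov [17] found that $\alpha(n,K)\to0$ as $K\to\infty$. This left open how fast the regularity deteriorates. We prove that, for $n\ge3$ and $K\ge K_0(n)$,

$$\exp(-CK^{n-1})\le\alpha(n,K)\le\exp(-cK^{n-1}), \tag{1.3}$$

where $c$ and $C$ are positive and depend only on $n$. The new part is the upper bound.

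Our cylinder barriers can be interpreted through the method by which Ichiba and Karatzas [6] studied triple collisions. They compare the distance from a subspace of codimension two with a Bessel process, whose *effective dimension* is read off from $A$. An effective dimension of order $K$ makes a cylinder around such a subspace hard to enter, by a factor $e^{-cK}$. We show that about $K^{n-2}$ such factors can be multiplied, for two disjoint regions at once.

Section 2 recalls the comparison and states the two halves of (1.3) as Propositions 1 and 2. In Section 3 we construct two supersolutions, at least one of which is very large at every point (Proposition 3). Section 4 applies them to prove the upper bound. The remaining proofs are in the Appendix.

The closest earlier work concerns a single supersolution. Mooney [12], Le [10] and Nascimento and Teixeira [15] bounded the integrability exponent of its Hessian from below by negative powers of $K$. The lower bound in (1.3) follows from Mooney's method and is included for completeness. Armstrong, Silvestre and Smart [1] and Mooney [12] gave examples that limit the Hessian exponent. Those examples do not bound $\alpha(n,K)$, and we know of no earlier upper bound for it that decays faster than exponentially in $K$.

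## 2. A first approach

### 2.1. The setting

Throughout, $n\ge3$, and $c,C$ denote positive constants that depend only on $n$. Since $\alpha(n,K)$ is nonincreasing in $K$, we take $K$ to be a large integer. For a symmetric matrix $M$ we write $M[\tau]=\tau^\top M\tau$.

We shall use one result on weak uniqueness. If $I\le A\le KI$ and $A$ is continuous outside one point, then the martingale problem for $\mathcal A$ is well posed; see [3] and [8].

### 2.2. Comparison with Bessel processes

Let $\Pi$ be an orthogonal projection and put $\varrho=|\Pi x|$. Then

$$\mathcal Af(\varrho)=\frac{A[\Pi x]}{2\varrho^2}\Big(f''+\frac{\mathfrak d-1}{\varrho}f'\Big),\qquad \mathfrak d(x):=\frac{\varrho^2\operatorname{tr}(\Pi A)}{A[\Pi x]}. \tag{2.1}$$

For $\Pi=I$, the function $\mathfrak d$ is the effective dimension of Meyers and Serrin [11], which also lies behind the example of Bass and Pardoux [2]. When the kernel of $\Pi$ is $\{x_1=x_2=x_3\}$, it is the function $\widetilde R$ of [6].

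Since $\mathfrak d\le nK$, the function $|x|^{-nK}$ is always a subsolution. Together with a contact-set argument, this gives the following result, proved in Section A.1.

**Proposition 1.** *We have $\alpha(n,K)\ge\exp(-CK^{n-1})$.*

In the other direction we have the main result, proved in Section 4.

**Proposition 2.** *We have $\alpha(n,K)\le\exp(-cK^{n-1})$.*

**Remark 2.1.** Harnack's inequality with constant $H$ reduces the oscillation by the factor $1-1/H$ from $B_1$ to $B_{1/2}$. Proposition 2 therefore forces $H\ge\exp(cK^{n-1})$. For the same reason, some diffusion (1.1) started in $B_{1/2}$ hits some closed set filling half of that ball, before leaving $B_1$, with probability at most $\exp(-cK^{n-1})$. By (2.1), a ball of fixed radius is hit with probability at least $e^{-CK}$. So balls are far from being the hardest sets to hit.

## 3. A second approach

We modify two functions on finer and finer scales, and describe the effect on their Hessians as a game. Adding rapid oscillations in this way is the method of convex integration; see Müller and Šverák [13]. Lemma 3.5 uses a variant of the staircase laminates of Faraco [5] and of Conti, Faraco and Maggi [4]. A different multiscale construction for equations of this type appears in Nadirashvili [14].

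### 3.1. Positions and moves

Let $M$ be symmetric, with eigenvalues $\lambda_1\le\dots\le\lambda_n$, and put $\theta(M)=\max(-\lambda_1,0)$. When $\theta(M)>0$, define

$$x_i(M)=\frac{\lambda_i^+}{\theta(M)},\qquad r(M)=\max\Big\{1,\frac{\operatorname{tr}M}{\theta(M)}\Big\},\qquad w(M)=\frac1{r(M)}.$$

We call $r$ the *ratio* and $w$ the *wealth*. Note that $\|M\|\le nr\theta$ and $r\le1+nx_n$. If $e$ is a unit eigenvector for $\lambda_1$, then

$$\operatorname{tr}\big((I+(K-1)e\otimes e)M\big)\le(r(M)+1-K)\,\theta(M). \tag{3.1}$$

A *position* is a pair $(M,N)$ of such matrices with ratios at most $K$. Its *score* is $\log(\theta(M)\theta(N))$.

Set $\varepsilon=K^{-10n}$ and $\Omega=K^{\kappa}$, where $\kappa=\kappa(n)$ is large enough for Lemmas 3.1–3.3. A *barrier of order* $\rho\in[1,K]$ is a smooth function $G\ge0$ on $\mathbb R^n$ such that, with $g=1+\|D^2G\|$,

$$g\le4^K,\qquad G+|DG|+|D^3G|\le\Omega g,\qquad\|D^2G\|\le1+\rho\,\theta(D^2G). \tag{3.2}$$

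The zero function is a barrier of order $1$.

A *pattern* for $M$ consists of a barrier $G$ and a smooth $\phi\ge0$ with $\|\phi\|_{C^3}\le\Omega$. We require the matrices

$$M(y):=M+\theta(M)\,D^2(\phi+G)(y),\qquad y\in\mathbb R^n,$$

to satisfy $\theta(M(y))\ge\theta(M)/K$ and $r(M(y))\le K$.

A *move* is a choice of patterns for $M$ and for $N$. *Waiting* means choosing zero patterns. An *outcome* of a move is any pair $(\widehat M,\widehat N)$ of one of two kinds.

- *Regular:* for some $y$, both $\widehat M\le M(y)+\varepsilon\theta(M(y))I$ and $\widehat N\le N(y)+\varepsilon\theta(N(y))I$.
- *Exceptional:* $\theta(\widehat M)\ge\theta(M)$ and $r(\widehat M)\le4n\rho$, where $\rho$ is the order of the barrier used for $M$; and likewise for $N$.

The player is told the kind of the outcome, and $y$.

In a regular outcome, passing from $M(y)$ to $\widehat M$ lowers $\theta$ by at most a factor $1-\varepsilon$. It raises $r$ and each $10+x_i$ by at most a factor $1+C\varepsilon$. Our plays have fewer than $K^n$ moves, so these *rounding errors* accumulate to a factor $1+O(K^{-9n})$. No move lowers the score by more than $2\log(2K)$.

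### 3.2. Three moves

The following lemmas are proved in Sections A.2–A.4. In the first two, the requirement that ratios and orders be at most $K$ is checked when the moves are used.

The first lemma says that, while $N$ is being split, the wealth of $M$ can be staked on the result at almost fair odds.

**Lemma 3.1 (Splitting move).** *Let $\xi$ be a unit vector orthogonal to an eigenvector of $N$ for $\lambda_1(N)$. Let $-K\le s_0<0<s_1\le K$, and let $(p_0,p_1)$ be the probability vector with $p_0s_0+p_1s_1=0$. Suppose that $w_0,w_1\in[2/K,1]$ and*

$$p_0w_0+p_1w_1\le w(M)-\varepsilon.$$

*There is a move without barriers such that, for every $y$, we have $N(y)=N+s\,\theta(N)\,\xi\otimes\xi$ with some $s\in[s_0,s_1]$. Moreover, either $w(M(y))=1$, or $s=s_i$ and $w(M(y))\ge w_i$ for some $i$.*

The second move inserts barriers around subspaces of codimension two. In terms of (2.1), they correspond to an effective dimension of order $s$.

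**Lemma 3.2 (Cylinder move).** *There is an absolute constant $p_*\in(0,1)$ with the following property. Let the strength $s\in[\log K,K]$ be an integer, and let $2/K\le w_1\le w_0\le1$ satisfy*

$$p_*/w_1+(1-p_*)/w_0\ge r(M). \tag{3.3}$$

*There is a move with no barrier for $M$ and a barrier of order $Cs$ for $N$ such that, for every $y$,*

$$x_{n-1}(N(y))\le Cr(N),\qquad x_n(N(y))\le C(r(N)+s),$$

*and one of the following holds:*

- *(miss) $w(M(y))\ge w_0$;*
- *(hit) $w(M(y))\ge w_1$, $r(N(y))=1$ and $\theta(N(y))\ge3^s\theta(N)$.*

By Jensen's inequality, (3.3) holds if $p_*w_1+(1-p_*)w_0\le w(M)$.

The third move needs small ratios, but it cannot miss.

**Lemma 3.3 (Lattice move).** *Let $R\ge\log K$ be an integer bounded by a fixed power of $\log K$. There are barriers $G_1,G_2$ of order $R^C$, depending only on $n$ and $R$, with*

$$\max(g_1,g_2)\ge3^R\quad\text{everywhere}.$$

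*If $r(M)\le R$, each $G_i$ can be completed to a pattern for $M$ such that $r(M(y))\le R^C$ and $\theta(M(y))\ge R^{-C}g_i(y)\theta(M)$ for all $y$.*

The lattice move uses $G_1$ for $M$ and $G_2$ for $N$.

### 3.3. From moves to functions

The shell $\mathfrak S=[-2,2)^n\setminus[-1,1)^n$ is a fundamental domain for $x\mapsto2x$. Divide it into the *halves*

$$\mathfrak S_1=[-\tfrac32,\tfrac32)^n\setminus[-1,1)^n,\qquad \mathfrak S_2=\mathfrak S\setminus\mathfrak S_1.$$

Each play of the game belongs to one half.

The steps of the game follow a schedule fixed in advance. At an *ordinary step*, any move is allowed. A *lattice step* has a parameter $R$ and is reserved for one half. Plays of that half may make the lattice move, and all other plays wait.

At a lattice step, exceptional outcomes are defined with $\rho$ equal to the order of $G_1,G_2$, even for plays that wait. Exceptional outcomes of the lattice move must also satisfy, for some $y$,

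$$\theta(\widehat M)\ge g_1(y)\theta(M)/(2\rho),\qquad\theta(\widehat N)\ge g_2(y)\theta(N)/(2\rho). \tag{3.4}$$

Thus every outcome of a lattice move has ratios at most $R^C$ and raises the score by at least $R$.

Write $\theta_u=\theta(D^2u)$. For $L\ge1$, call $u$ *$L$-regular* if $u+\log|x|$ is smooth on $\mathbb R^n\setminus\{0\}$ and invariant under $x\mapsto2x$, and if

$$\theta_u>0,\qquad|D^3u|\le L\theta_u\qquad\text{on }\mathfrak S.$$

The next lemma, proved in Section A.5, shows that a step costs only a power of $K$ in regularity, however large its barriers are.

**Lemma 3.4.** *Let $u,v$ be $L$-regular. Suppose that, for each $x\in\mathfrak S$, the pair $(D^2u(x),D^2v(x))$ is a position, and that a move allowed at the current step has been chosen for it.*

*Then there are $K^CL$-regular functions $\hat u,\hat v$ such that, for each $x\in\mathfrak S$, the pair $(D^2\hat u(x),D^2\hat v(x))$ is an outcome of the move chosen at some point of the same half. Moreover,*

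$$0\le\hat u-u\le\theta_{\hat u},\qquad\theta_{\hat u}\ge\theta_u/(4K)\qquad\text{on }\mathfrak S,$$

*and likewise for $v$.*

### 3.4. The strategy

Let $a=\lfloor K/(8C_3)\rfloor$. The constants $C_1,C_2,C_3\ge1$ are chosen below, in this order, and do not depend on $a/K$. Put

$$V(N)=\prod_{i=2}^n(10+x_i(N)).$$

By Lemma 3.2 we can fix $C_1$ so that a cylinder move of strength $a$, made when $x_n(N)\le20$, gives $V(\widehat N)\le C_1a$ in every regular outcome.

Call a position *balanced* if both ratios are at most $C_2a$. Take $C_2$ so large that this covers the exceptional outcomes of that cylinder move, and also all positions with $w(M)\ge1/(2a)$ and $x_n(N)\le3C_1a$.

**Lemma 3.5.** *Suppose that $V(N)\le2C_1a$ and $w(M)\ge3/K$. Within $C\log^2K$ splitting moves, the player can force one of the following:*

- *a balanced position;*
- *a position with $x_n(N)\le20$, in which $w(M)$ has fallen by at most $C_4a^{1-n}$.*

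*Proof.* Stop as soon as the position is balanced or $x_n(N)\le20$. We keep an auxiliary number $z$, initially $4C_1a$, and put $\omega=(2/a)^n$. Three properties are maintained:

1. $x_n(N)\le3C_1a$;
2. $V(N)\le(5/6)^dz$, where $d$ is the number of outcomes with $s=s_0$ so far;
3. $w(M)-\omega z$ falls by at most $C\varepsilon$ per move, and so stays above $2.5/K$.

Suppose we have not stopped. Then $\omega z<w(M)<1/(2a)$, so $V(N)\le z<(a/2)^{n-1}$. Hence $x:=x_2(N)$ satisfies $10+x<a/2$.

Split along an eigenvector for $\lambda_2(N)$, with

$$s_0=-2-x,\qquad s_1=a-x,\qquad z_0=\frac{8z}{10+x},\qquad z_1=\frac{(10+a)z}{10+x}.$$

Here $p_1=(x+2)/(a+2)$, which gives $p_0z_0+p_1z_1=z$. The numbers

$$w_i=w(M)-\varepsilon+\omega(z_i-z)$$

lie in $[2/K,1]$, so Lemma 3.1 applies. Exceptional outcomes, and those with $w(M(y))=1$, are balanced. In the other cases $s=s_i$, and we replace $z$ by $z_i$.

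If $s=s_1$, the factor $10+x$ of $V$ becomes at most $10+a$. So $V/z$ does not increase, apart from rounding.

If $s=s_0$, then $\theta(N)$ at least doubles. The factor $10+x$ is replaced by $10$, and no other factor increases. Since $x_n>20$, the factor $10+x_n$ shrinks to at most $2/3$ of its value. So $V/z$ is multiplied by at most $\frac{10}{8}\cdot\frac23=\frac56$, apart from rounding.

Initially $V/z\le1/2$ and $x_n\le2C_1a$, so all three properties persist.

Before stopping we have $1\le V\le z\le a^n$. Thus $s=s_0$ occurs at most $C\log K$ times. Each occurrence of $s=s_1$ at least doubles $z$, so at most $C\log K$ of these are consecutive. This bounds the number of moves. The bound on the loss of wealth follows from property 3. $\square$

Put $s_*=\lceil\log^5K\rceil$. Choose $m=\lceil C\log K\rceil$ so that a binomial variable with parameters $(m,p_*)$ is smaller than $p_*m/2$ with probability at most $a^{-n}$.

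A *round* consists of $\lceil C\log^3K\rceil$ ordinary steps followed by two lattice steps. These are reserved for $\mathfrak S_1$ and $\mathfrak S_2$ in turn, and have parameters $R_1,R_2$ chosen in the next proof.

**Lemma 3.6.** *Suppose that $V(N)\le2C_1a$ and $w(M)\ge1/(2C_3a)$. In one round, keeping all ratios below $K/2$, the player can force a position in which again $V(N)\le2C_1a$ and one of the following holds:*

1. *the score has risen by at least $p_*ma/2$, and $w(M)$ has fallen by at most $3C_4ma^{1-n}$;*
2. *the score has risen by at least $s_*/2$, and $w(M)\ge1/(C_3a)$.*

*In the second case the names of $M$ and $N$ may have been exchanged.*

*Proof.* We make $m$ attempts, and break off if the position becomes balanced. An attempt consists of Lemma 3.5 followed by a cylinder move of strength $a$.

Let $q$ be the probability of ending with fewer than $p_*m/2$ hits, given the results so far, if the remaining attempts were independent trials with success probability $p_*$. Let $q_1$ and $q_0$ be its next values after a hit and after a miss. In the cylinder move take

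$$w_i=w(M)+(q_i-q)/a.$$

This is admissible, because $q_1\le q_0$ and $p_*q_1+(1-p_*)q_0=q$. Each attempt lowers $w(M)-q/a$ by at most $2C_4a^{1-n}$. Initially $q\le a^{-n}$ and $w(M)\ge4/K$, so the wealth stays above $3/K$.

Suppose that all attempts are completed. If there were fewer than $p_*m/2$ hits, then $q=1$, so $w(M)\ge1/a$ and the position is balanced. Otherwise we wait until the end of the round. All losses of score in a round total $O(\log^4K)$, and the first alternative holds.

It remains to play from a balanced position. Make a cylinder move of strength $s_*$, with $w_0=1$ and $w_1=p_*/r(M)$. After a hit, $r(N)\le2$ and $r(M)\le Ca$, and we wait. After any other outcome, $r(M)\le4n$ and $r(N)\le Ca$.

In the latter case repeat this move with the roles of $M$ and $N$ exchanged. After a hit we again wait. After any other outcome, both ratios are at most $Cs_*$.

In this last case we wait for the lattice step of our half and make the lattice move. Choose $R_1$ to be a large multiple of $s_*$, and $R_2$ a large fixed power of $R_1$. Then the ratios are at most $R_i$ when the $i$th lattice step arrives.

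In each of these three cases the score rises over the round by at least $s_*-O(\log^4K)$. At the end, one ratio is bounded by a power of $\log K$; we call that matrix $N$. The other ratio is at most $Ca$.

Finally, take $C_3$ larger than every constant that multiplied $a$ in the bounds on ratios and orders above. This gives the second alternative and makes all the moves admissible. $\square$

**Proposition 3.** *There are numbers $b\ge cK^{n-1}$ and $L\le e^{Cb/\log K}$, and $L$-regular functions $u,v$ whose Hessians have ratios at most $K/2$, such that on $\mathfrak S$*

$$\theta_u\theta_v\ge e^b,\qquad0\le u+\log|x|\le L\theta_u,\qquad0\le v+\log|x|\le L\theta_v.$$

*Proof.* Start from $u=v=-\log|x|$. These functions are $C$-regular, their ratios equal $1$, and the score is at least $-C$.

Let $b=c_1a^{n-1}$ with $c_1$ small. Apply Lemma 3.6 until the score at the end of a round exceeds $2b$, and wait thereafter. At most $1+Cb/(ma)$ rounds are of the first type. Their total cost in wealth is at most $Cc_1/a+o(1/a)$, which is less than $1/(2C_3a)$ when $c_1$ is small. So the hypotheses of Lemma 3.6 remain in force.

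Every round raises the score by at least $s_*/2$. Hence, after a fixed number $T\le Cb/\log^2K$ of steps, every play has score at least $b$.

Now apply Lemma 3.4 at each of these steps. Each point of $\mathfrak S$ inherits the history of the point whose move produced its position, and chooses its next move by the strategy. The final functions are $K^{CT}$-regular and satisfy $\theta_u\theta_v\ge e^b$. Summing the increments gives

$$0\le u+\log|x|\le T(4K)^T\theta_u,$$

and likewise for $v$. $\square$

## 4. Application

### 4.1. A diffusion with two phases

Take $u,v$ from Proposition 3. Subtract constants so that $P=u+\log|x|$ and $Q=v+\log|x|$ both have minimum $0$. Then, for all $x\ne0$,

$$P\le CL\,|x|^2\theta_u,\qquad|x|^2\theta_u\le CL^2(1+P), \tag{4.1}$$

and likewise for $Q$ and $v$. The first inequality comes from Proposition 3. For the second, take $x\in\mathfrak S$ and the segment of half-length $c/L$ through $x$ in the direction of the lowest eigenvector. Along it, the second derivative of the nonnegative function $P$ is at most $C-\theta_u(x)/2$.

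Cover $\mathfrak S$ by balls of radius $\ell_0=1/(K^2L)$ with bounded overlap. At the center of each ball, select the function, $u$ or $v$, with the smaller $\theta$. Attach to the ball the matrix $I+(K-1)e\otimes e$, where $e$ is a lowest unit eigenvector of the selected Hessian. Combine these matrices by a partition of unity that is invariant under $x\mapsto2x$.

The result is a field $A$ with $I\le A\le KI$ and $A(2x)=A(x)$, smooth outside the origin. On $\mathfrak S$ it satisfies $|D^jA|\le C_jK\ell_0^{-j}$. By (3.1) and $L$-regularity,

$$\mathcal Au\le-\theta_u\ \text{ where }2\theta_u\le\theta_v,\qquad\mathcal Av\le-\theta_v\ \text{ where }2\theta_v\le\theta_u. \tag{4.2}$$

Put $\Lambda=e^{b/4}$. By (4.1) and the bound $|x|^4\theta_u\theta_v\ge e^b$, we have $2\theta_u\le\theta_v$ within distance $c|x|/L$ of any point $x$ with $P(x)\le\Lambda+1$. The symmetric statement holds for $Q$. In particular, the sets $\{P<\Lambda\}$ and $\{Q<\Lambda\}$ are disjoint.

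### 4.2. The exit operator

Let $X$ be the diffusion with covariance $A$, which is well defined by Section 2.1. Let $\tau_\rho$ be its exit time from $B_\rho$. For functions on the unit sphere, define

$$\mathcal Tf(x)=\mathbb E_xf(X(\tau_2)/2).$$

By scaling and the strong Markov property,

$$\mathcal T^kf(x)=\mathbb E_{2^{-k}x}f(X(\tau_1)). \tag{4.3}$$

The functions $f_1=(1-P/\Lambda)^+$ and $f_2=(1-Q/\Lambda)^+$ are positive on disjoint sets. We claim that on the unit sphere

$$f_i\not\equiv0,\qquad\mathcal Tf_i\ge(1-2/\Lambda)f_i,\qquad i=1,2. \tag{4.4}$$

By symmetry, take $i=1$. The function $u$ has no local minimum and tends to $\infty$ at the origin. So its minimum over $\overline B_1$ is attained on the sphere. This minimum is at most $\log2$, because $P$ vanishes somewhere in $\{1/2\le|x|\le1\}$. Hence $f_1\not\equiv0$.

Now let $|x|=1$ and $P(x)<\Lambda$. Run $X$ until it leaves the ball of radius $c/L$ around $x$, which takes expected time at least $c/(KL^2)$. From then on, let $\sigma$ be the first time at which $X$ is outside $B_2\cap\{u<\Lambda\}$. Up to time $\sigma$ the path stays away from the origin, and the first inequality of (4.2) applies. Also,

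$$P(X(\tau_2))\wedge\Lambda\le u(X(\sigma))+\log2.$$

Itô's formula and (4.1) now give

$$\mathcal T(P\wedge\Lambda)(x)\le P(x)+1-\frac{c\,\theta_u(x)}{KL^2}\le P(x)+1-\frac{c\,P(x)}{KL^3}.$$

If $P(x)\ge KL^3/c$, this yields $\mathcal Tf_1(x)\ge f_1(x)$. Otherwise $f_1(x)\ge1/2$ and $\mathcal Tf_1(x)\ge f_1(x)-1/\Lambda$. This proves (4.4).

### 4.3. Proof of Proposition 2

The constant $C_*$ in (1.2) is arbitrary, so (4.4) must be turned into a statement about the spectrum of $\mathcal T$. The next two lemmas do this; see Sections A.6 and A.7.

**Lemma 4.1.** *The operator $\mathcal T$ has a kernel bounded by $(KL)^C$ with respect to normalized surface measure. If $0<\alpha<\alpha(n,K)$, then $\operatorname{osc}\mathcal T^kf\le C_*2^{-k\alpha}\sup|f|$ for all bounded measurable $f$ and all $k\ge1$.*

**Lemma 4.2.** *Let $\mathcal T$ be a Markov operator on a probability space, with kernel bounded by $\mathfrak D$. Suppose that:*

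- *$\operatorname{osc}\mathcal T^kf\le C_*(1-\delta)^k\sup|f|$ for all $k\ge1$ and all bounded $f$, with some $\delta\in(0,1)$;*
- *there are bounded functions $f_1,f_2\ge0$, neither a.e. zero, with $f_1f_2=0$ and $\mathcal Tf_i\ge(1-q)f_i$, where $0<q<1/5$.*

*Then $\delta\le120\,q\,\mathfrak D^2$.*

Apply these lemmas with $q=2/\Lambda$ and $\delta=1-2^{-\alpha}\ge\alpha/2$. For every $\alpha<\alpha(n,K)$ we obtain

$$\alpha\le C(KL)^Ce^{-b/4}\le e^{-b/5},$$

since $\log L=O(b/\log K)$. As $b\ge cK^{n-1}$, Proposition 2 follows. $\square$

## Appendix

### A.1. Proof of Proposition 1

Let $u\ge0$ be smooth on $\overline B_6$, with $\mathcal Au\le0$ and $\inf_{B_1}u\le1$. We show that $u\le\exp(CK^{n-1})$ on more than half of $B_1$. We slide paraboloids as in Savin [18] and Mooney [12].

Fix a small $\rho=\rho(n)$. For $y\in B_2$, compare $u$ on $B_4(y)\setminus B_\rho(y)$ with a multiple of $|x-y|^{-nK}-4^{-nK}$. This shows that $\overline B_\rho(y)$ contains a point where $u\le M_0:=e^{CK}$.

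For $t\ge M_0/\rho^2$, let $U_t$ be the convex envelope of $u+t|x|^2/2$ on $\overline B_6$. Let $F_t\subset B_1$ be the set where the two functions agree. These sets increase with $t$.

Every $y\in B_{3/2}$ is a convex combination of points within distance $C\rho$ at which $u\le M_0$. Therefore

$$0\le U_t(y)-t|y|^2/2\le Ct\rho^2,$$

with $C$ independent of $\rho$. It follows that $u\le Ct$ on $F_t$, and that every subgradient $p$ of $U_t$ at $y\in B_1$ satisfies $|p-ty|\le Ct\rho$.

Take $y\in B_{1-C\rho}\setminus F_t$ and put $z=(y+p/t)/2$. Let $x$ minimize $u+t|\cdot-z|^2$. Then $|x-z|\le2\rho$, so $x\in F_{2t}$ and

$$z=x+Du(x)/(2t).$$

By monotonicity of the subdifferential, $y$ is a $2$-Lipschitz function of $z$. If $x$ belonged to $F_t$, then $x$ and its subgradient $Du(x)+tx$ would give the same $z$, forcing $x=y$. Hence $x\in F_{2t}\setminus F_t$.

On $F_{2t}$, the eigenvalues of $D^2u$ lie in $[-2t,2nKt]$, and one of them is nonpositive. The area formula gives

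$$(1+nK)^{n-1}\,|F_{2t}\setminus F_t|\ge2^{-n}\,|B_{1-C\rho}\setminus F_t|.$$

So $F_t$ fills more than half of $B_1$ after $CK^{n-1}$ doublings of $t$, as claimed.

Now let $\mathcal Ah=0$ and $0\le h\le1$ on $\overline B_6$. Apply the claim to a multiple of whichever of $h$ and $1-h$ is at least $1/2$ on half of $B_1$. This gives $\operatorname{osc}_{B_1}h\le1-\exp(-CK^{n-1})$. Iterating over scales proves the proposition. $\square$

In Sections A.2–A.4 we normalize $\theta(M)=\theta(N)=1$, and $e$ is a unit vector with $Me=-e$. The functions $\phi$ are made nonnegative by adding constants.

### A.2. Proof of Lemma 3.1

Both patterns are $1$-periodic functions of $\xi\cdot y$. Put $\delta=\varepsilon/8$.

Take the step function equal to $s_i$ on an arc of length $p_i$, and convolve it with a mollifier supported in $[-\delta,\delta]$. The result has mean zero. We use it as $\phi''$ for $N$. The lowest eigenvector of $N$ is unaffected, so $\theta(N(y))\ge1$.

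Next take the step function equal to $1$ within $2\delta$ of the two jumps and to $w_i$ on the rest of the $i$th arc. Let $\tilde w$ be its convolution with the same mollifier. The mean of $\tilde w$ is at most $w(M)$. Within $\delta$ of a jump, $\tilde w=1$. Elsewhere on the $i$th arc, $s=s_i$ and $\tilde w\ge w_i$.

With $r=r(M)$ and $\gamma=(\xi\cdot e)^2$, put

$$t=\frac{1-r\tilde w}{\tilde w+\gamma}.$$

For $M_t=M+t\,\xi\otimes\xi$ we compute

$$-M_t[e]=\tilde w\,\frac{1+r\gamma}{\tilde w+\gamma}\ge\frac1K,\qquad\operatorname{tr}M_t\le r+t=\frac{1+r\gamma}{\tilde w+\gamma}.$$

Hence $w(M_t)\ge\tilde w$.

As a function of $\tilde w$, the number $t$ is convex and decreasing, and vanishes at $w(M)$. By Jensen's inequality its mean $\bar t$ is nonnegative. We use $t-\bar t$ as $\phi''$ for $M$. Then $M(y)\le M_t$, which gives the assertion. All $C^3$ norms are at most $K^C$. $\square$

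### A.3. Proof of Lemma 3.2

Fix a smooth nonincreasing function $\zeta$, equal to $3$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We shall use the following estimate several times. If $0\le\eta\le3$ and $|D^j\eta|\le C\mu^j$ for $j\le3$, then for integers $s\ge3$

$$|D^j\eta^s|\le C(s\mu)^j(\eta^s+2^{-s}),\qquad j\le3. \tag{A.1}$$

It follows from $\eta^{s-i}\le2^i(\eta^s+2^{-s})$.

Let $e'$ be a unit vector with $Ne'=-e'$. Since $n\ge3$, there are orthonormal vectors $\xi_1,\xi_2\perp e$ with $\xi_1\perp e'$. Let $\Pi$ be the projection onto their span. All functions below depend only on $z=(\xi_1\cdot y,\xi_2\cdot y)$. They are described on $[-\frac12,\frac12]^2$ and extended periodically.

*The pattern for $M$.* Fix a smooth $\beta$ with values in $[0,1]$, supported in $\{|z|\le1/16\}$, with mean $p_*>0$. Put $r_i=1/w_i$, and solve

$$\Delta\phi=(r_1-r_0)(\beta-p_*)$$

on the torus. Then $M(y)[e]=-1$, and (3.3) gives $\operatorname{tr}M(y)\le r_0+(r_1-r_0)\beta$. So the wealth is at least $w_1$ everywhere, and at least $w_0$ where $|z|>1/16$.

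*The pattern for $N$.* Fix a smooth periodic $k$ with $k''=-1$ on $[-\frac14,\frac14]$. Fix a smooth $\psi$, supported in $\{|z|<1/4\}$, with $\Delta\psi\le1/2$ everywhere and $D^2\psi\le-c\Pi$ on $\{|z|\le1/8\}$. Put

$$\phi=H\big(k(z_1)+\psi(z)\big),\qquad N_0=N+D^2\phi,$$

where $H$ is a large constant multiple of $r(N)$. Then $\|N_0\|\le Cr(N)$, and:

- $N_0[e']=-1$ where $|z_1|>1/4$;
- $\operatorname{tr}N_0\le-n$ where $|z_1|\le1/4$;
- $N_0\le-I$ on the range of $\Pi$ where $|z|\le1/8$.

In particular $\theta(N_0)\ge1$ everywhere.

With $\varrho=|z|$, define

$$h(\varrho)=\zeta(16\varrho)^s,\qquad G=\int_\varrho^\infty t\,h(t)\,dt.$$

Writing $\hat z$ for the radial unit vector, we have

$$D^2G=-h\Pi+\varrho|h'|\,\hat z\otimes\hat z.$$

The angular direction gives $\theta(D^2G)\ge h$. Together with $G\le h$ and (A.1), this proves (3.2) with order $Cs$.

The same direction gives $\theta(N(y))\ge1+h$. Since the positive term in $D^2G$ has rank one,

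$$\lambda_{n-1}(N(y))\le Cr(N),\qquad\lambda_n(N(y))\le Cr(N)+Cs(1+h).$$

Finally, on $\{|z|\le1/16\}$ we have $h=3^s$ and $h'=0$, so $\operatorname{tr}N(y)<0$. These points are hits. $\square$

### A.4. Proof of Lemma 3.3

Identify $\mathbb R^3$ with the span of the first three coordinate vectors $\mathbf e_1,\mathbf e_2,\mathbf e_3$, and let $\Pi$ be the projection onto it. Let $\xi_1,\dots,\xi_J$ list the nonzero vectors of $\mathbb Z^3$ of length at most $C_0R$, where $C_0=C_0(n)$ is large. Given offsets $\omega_j$, we call the numbers $y_j=\xi_j\cdot y+\omega_j$ the *phases* at $y$.

*Step 1: two families of offsets.* Put $\delta=R^{-16}$, and choose two families of offsets independently and uniformly in $[0,1]$.

Any four of the vectors $\xi_j$ satisfy a nontrivial integer relation with coefficients at most $CR^3$. Suppose that, at some $y$, two phases of each family are within $\delta$ of $\mathbb Z$. Then the corresponding combination of the four offsets is within $CR^3\delta$ of $\mathbb Z$. The probability that this happens for some quadruple is at most $CJ^4R^3\delta<1$.

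So we can fix the offsets in such a way that, at every $y$, one of the two families has at most one phase within $\delta$ of $\mathbb Z$.

*Step 2: the barrier of a family.* Put

$$\sigma_j=\sin^{-2}(\pi y_j),\qquad S=\sum_j\sigma_j,\qquad S_k=\sum_{j\ne k}\sigma_j,\qquad\Sigma=J/\delta^2.$$

The list contains $\pm\mathbf e_1,\pm\mathbf e_2,\pm\mathbf e_3$. Hence $D^2S\ge\Pi$ and $D^2S_k\ge\Pi$ wherever these functions are finite.

With $F_\Sigma(t)=\int_t^\infty\zeta(t'/\Sigma)^R\,dt'$, define

$$G=\sum_kF_\Sigma(S_k)+\Gamma F_{4\Sigma}(S),\qquad h=\sum_k\zeta(S_k/\Sigma)^R+\zeta(S/(4\Sigma))^R.$$

Each term vanishes near the singularities of its argument, so $G$ is smooth. The Hessian of the first sum is at most $R^C3^R\Pi$. We choose $\Gamma$ to be a larger power of $R$, so that

$$D^2G\le-h\Pi\qquad\text{where }S<4\Sigma. \tag{A.2}$$

By (A.1),

$$G+|DG|+\|D^2G\|+|D^3G|\le R^C(h+2^{-R}). \tag{A.3}$$

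Call an index $j$ *singular* at $y$ if $\sigma_j(y)\ge8\Sigma$. If two indices are singular, then $G$ and $h$ vanish near $y$.

Suppose that at most one index is singular. We claim that every three-dimensional subspace $E\subset\mathbb R^n$ contains a unit vector $\tau$ with

$$D^2G[\tau]\le-h|\Pi\tau|^2,\qquad\tau\perp\xi_j\text{ if }j\text{ is singular}. \tag{A.4}$$

If $S_k<2\Sigma$ for two values of $k$, then $S<4\Sigma$, no index is singular, and (A.2) applies.

Otherwise let $\sigma_k$ be the largest of the $\sigma_j$. Only $k$ can be singular, and only $F_\Sigma(S_k)$ and $F_{4\Sigma}(S)$ can contribute to $D^2G$. Choose $\tau\in E$ orthogonal to $\xi_k$ and to $DS_k$. Then $\tau$ is also orthogonal to $DS$ if $S$ is finite, and convexity gives (A.4).

Taking $E=\mathbb R^3$ shows that $\theta(D^2G)\ge h$. With (A.3), this proves that $G$ is a barrier of order $R^C$, and that

$$1+h\le g\le R^C(1+h).$$

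By Step 1, at every point one family has $S_k\le\Sigma$ for some $k$. For that family $g\ge3^R$.

*Step 3: the function $\phi$.* Since $\|M\|\le nR$, there is a vector $\mathbf m\in\mathbb Z^n$, nearly parallel to $e$, with

$$|\mathbf m|\le C_0R,\qquad m_3\ne0,\qquad M[\mathbf m]\le-|\mathbf m|^2/2.$$

The vectors $\xi_p=(m_3,0,-m_1)$ and $\xi_q=(0,m_3,-m_2)$ belong to our list and are orthogonal to $\mathbf m$.

Let $E=\operatorname{span}(\mathbf m,\mathbf e_1,\mathbf e_2)$. Write $\tau\in E$ as $t\mathbf m+\tau_0$ with $\tau_0\in\operatorname{span}(\mathbf e_1,\mathbf e_2)$. Then

$$(\xi_p\cdot\tau)^2+(\xi_q\cdot\tau)^2=m_3^2|\tau_0|^2,\qquad|\tau|\le CR\,|\Pi\tau|.$$

So, for $H=CR^2$,

$$M[\tau]-H\big((\xi_p\cdot\tau)^2+(\xi_q\cdot\tau)^2\big)\le-|\tau|^2/8,\qquad\tau\in E. \tag{A.5}$$

Take a periodic function $k$ with $\|k\|_{C^3}\le R^C$ and with $k''(t)=-1$ wherever $\sin^{-2}(\pi t)\le8\Sigma$. Put

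$$\phi=H\big(k(y_p)+k(y_q)\big).$$

If two indices are singular at $y$, then $h=0$ and $M(y)[\mathbf m]=M[\mathbf m]$. Otherwise take $\tau$ from (A.4). For this $\tau$, the number $(M+D^2\phi)[\tau]$ equals the left side of (A.5). In both cases

$$\theta(M(y))\ge\tfrac18+R^{-C}h.$$

Since $\|M(y)\|\le R^C(1+h)$, the lemma follows. $\square$

### A.5. Proof of Lemma 3.4

We describe $\hat u$. The function $\hat v$ is built with the same cubes, cutoffs and frequency. The idea is to make both functions strongly concave across thin layers, and to cut off the patterns inside these layers.

*Parameters.* Put

$$H=10^3nK\Omega,\qquad\varepsilon_1=\varepsilon/(K^2\Omega),\qquad\delta=\varepsilon_1/(CH).$$

Choose a $1$-periodic $k\ge0$ with $\|k\|_{C^3}\le K^C$, such that $k''\le\varepsilon_1$ everywhere and $k''\le-H$ within $2\delta$ of $\mathbb Z$.

On $\{1/4<|x|_\infty<8\}$, the function $\log\theta_u$ is $CL$-Lipschitz. Mollification gives a smooth $\vartheta$ on $\{1/2<|x|_\infty<4\}$ with

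$$|\vartheta/\theta_u-1|\le\varepsilon_1/C,\qquad|D^j\vartheta|\le(CL/\varepsilon_1)^j\vartheta,\quad j\le3.$$

Tile $\mathfrak S$ by half-open cubes $Q$ of side $\ell$, where $1/\ell$ is an even integer comparable to $K^{\kappa_1}L$. Put $\nu=K^{\kappa_2}/\ell$. The exponents $\kappa_1,\kappa_2$ are large and depend only on $n$.

Let $M_Q$ be the Hessian of $u$ at the center of $Q$, and put $\theta_Q=\theta(M_Q)$. Let $(\phi_Q,G_Q)$ be the pattern chosen there. The *layer* of $Q$ is the set of its points within $2\delta\ell$ of $\partial Q$.

*The perturbation.* Fix a cutoff $\psi$, equal to $1$ on $\mathfrak S$ and supported in $\{3/4<|x|_\infty<3\}$. Let $\eta_Q$ be a cutoff at scale $\delta\ell$, supported inside $Q$ and equal to $1$ outside the layer. Put $\chi_Q=\eta_Q^{2K}$. At an ordinary step, set

$$Y(x)=\ell^2\psi\,\vartheta\sum_ik(x_i/\ell)+\nu^{-2}\sum_Q\theta_Q\chi_Q(x)\,(\phi_Q+G_Q)(\nu x),$$

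and define

$$\hat u(x)=u(x)+\sum_{j\in\mathbb Z}Y(2^jx).$$

At a lattice step, replace the terms containing the $G_Q$ by the single term

$$\nu^{-2}\vartheta\,\eta_*^{2K}\,G_1(\nu x).$$

Here $\eta_*$ is a cutoff equal to $1$ on the union of the cubes that make the lattice move, and supported within $\delta\ell$ of this union. These cubes lie in one half, so the dilates of the support are disjoint. Outside those cubes, the support meets only layers and their dilates. In either case, at most one barrier is present at any point.

*The Hessian.* Fix $x\in Q$. Let $G$ be the barrier present at $x$, evaluated at its fast argument, and let $\chi$ be its cutoff. If there is none, take $G=0$ and $\chi=1$. Put $\gamma=1+\chi g$. Then

$$\theta_Q^{-1}D^2\hat u(x)=\theta_Q^{-1}M_Q+Z+\chi_QD^2\phi_Q+\chi D^2G+E,\qquad\|E\|\le\varepsilon_1\gamma. \tag{A.6}$$

The diagonal matrix $Z$ collects the terms containing $k''$, from at most three dilates. It satisfies $Z\le6\varepsilon_1I$ everywhere, and $\operatorname{tr}Z\le-H/2$ in the layer.

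The error $E$ has three sources.

- The variation of $D^2u$ over $Q$, and the derivatives of $\psi\vartheta$, contribute at most $K^CL\ell$.
- Replacing $\vartheta$ by $\theta_Q$ in a lattice barrier contributes at most $(\varepsilon_1/C+CL\ell)\gamma$.
- Derivatives of the slow factors in front of the patterns contribute at most $K^C(\nu\ell)^{-1}\gamma$. This uses (A.1), (3.2) and the bound $2^{-2K}g\le1$.

So the bound on $E$ holds when $\kappa_1$ and $\kappa_2$ are large. The same estimates give

$$0\le\hat u-u\le\varepsilon_1\theta_Q\gamma,\qquad|D^3\hat u|\le K^CL\,\theta_Q\gamma. \tag{A.7}$$

*Outside the layer.* Here the cutoffs equal $1$. With $y=\nu x$, the definition of a pattern gives

$$\theta_Q\gamma\le CK\Omega\,\theta(M_Q(y)).$$

By (A.6), $D^2\hat u(x)\le M_Q(y)+\varepsilon\theta(M_Q(y))I$. The same holds for $\hat v$, with the same $y$. So the outcome is regular.

*Inside the layer.* The first three terms on the right of (A.6) add up to a matrix that is at most $3\Omega I$ and has trace at most $-H/4$. The whole right side therefore has trace at most $-H/4+2n\gamma$.

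If $\gamma\le H/(12n)$, this trace is at most $-n\gamma$. Then the ratio is $1$, and $\theta_{\hat u}\ge\gamma\theta_Q$.

Otherwise $\gamma>80K\Omega$. By (3.2), with $\rho$ the order of $G$,

$$\theta_{\hat u}/\theta_Q\ge(\gamma-3)/\rho-3\Omega-\varepsilon_1\gamma\ge\gamma/(2\rho)\ge1.$$

The ratio is then at most $4n\rho$.

In both cases the outcome is exceptional. In a cube that makes the lattice move we have $\chi=1$, so (3.4) holds as well.

At every point we have shown that $\theta_{\hat u}\ge\theta_Q/(2K)$ and $\theta_{\hat u}\ge\theta_Q\gamma/(CK\Omega)$. Together with (A.7), these bounds give the remaining assertions. $\square$

### A.6. Proof of Lemma 4.1

Let $A_j$ be smooth fields with $I\le A_j\le KI$ and $A_j=A$ outside $B_{1/j}$. By tightness and Krylov's occupation estimate, every limit of the corresponding laws solves the martingale problem for $A$. By uniqueness the laws converge, and so do the exit distributions on the unit sphere.

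For smooth boundary data, (1.2) holds for each $A_j$ and passes to the limit. It bounds the total variation distance between exit distributions, so it extends to bounded measurable data. With (4.3), this proves the second assertion.

For the first assertion, let $\mathcal G$ be the Green function of $A_j$ in $B_1$, for a starting point of norm $1/2$. Its integral is the expected exit time, which is at most $1$. Near the sphere, $\mathcal G$ solves

$$\sum_{i,k}\partial_{ik}(A_{ik}\mathcal G)=0$$

with zero boundary values. The exit density is at most $K|D\mathcal G|$.

Consider a ball of radius $\ell_0/K^5$ around a boundary point. Make the linear change of variables that turns $A$ at this point into $I$, and rescale to unit size. The coefficients are then uniformly close to $I$ in $C^3$, and the boundary is uniformly close to flat. The local maximum principle and the boundary Schauder estimate give

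$$|D\mathcal G|\le K^C\ell_0^{-n-1}\int\mathcal G\le(KL)^C$$

at that point. This bound is uniform in $j$ and passes to the limit. $\square$

### A.7. Proof of Lemma 4.2

The argument compares traces, in the spirit of the eigenvalue formula for Kemeny's constant; see [7].

Put $z=1-4q$ and

$$\varphi(t)=\frac{t^2}{1-t}=\frac1{1-t}-1-t.$$

On the open unit disc $\operatorname{Re}\varphi\ge-3/2$, while $|\varphi(t)|\le2|t|^2$ for $|t|\le1/2$. Hence $\operatorname{Re}\varphi(t)\ge-6|t|^2$ throughout the disc.

Let $\mathcal S$ be a sub-Markov operator with kernel bounded by $\mathfrak D$. Its eigenvalues $\mu_i$ on $L^2$ satisfy $|\mu_i|\le1$. By Weyl's inequality and Lidskii's theorem [19],

$$\sum_i|\mu_i|^2\le\mathfrak D^2,\qquad\Phi(\mathcal S):=\sum_{k\ge2}z^k\operatorname{tr}\mathcal S^k=\sum_i\varphi(z\mu_i).$$

The operator $\mathcal T$ maps $L^2$ boundedly into $L^\infty$. So the first hypothesis shows that its spectral radius modulo constants is at most $1-\delta$. Therefore

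$$\Phi(\mathcal T)\le\frac1{4q}+\frac{\mathfrak D^2}{\delta}.$$

Let $\mathcal T_i$ be obtained by restricting the kernel to $\{f_i>0\}\times\{f_i>0\}$. Since $\mathcal T_if_i\ge(1-q)f_i$, its spectral radius is at least $1-q$. By the Krein–Rutman theorem, the spectral radius of this positive compact operator is an eigenvalue. Thus

$$\Phi(\mathcal T_i)\ge\varphi(1-5q)-6\mathfrak D^2\ge\frac1{5q}-8\mathfrak D^2.$$

For $k\ge2$, the trace of $\mathcal T^k$ is the integral of a product of kernels over cycles of length $k$. The kernels are nonnegative and the two sets are disjoint, so

$$\Phi(\mathcal T)\ge\Phi(\mathcal T_1)+\Phi(\mathcal T_2).$$

Combining the last three displays gives $3/(20q)\le17\mathfrak D^2/\delta$. $\square$
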